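\documentclass[a4paper,leqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defs}[prop]{Definition}
\newtheorem*{asm}{Standing assumptions}
\renewcommand{\paragraph}[1]{\medskip\emph{#1}.\quad}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\dd}{\,\mathrm d}
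\allowdisplaybreaks

\begin{document}
\title[Sharpness of Shocks in Two Dimensions]{On the Microscopic Sharpness of Shocks in the Two-Dimensional Asymmetric Exclusion Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Exclusion process, microscopic shock, basic coupling, Whitney decomposition}

\begin{abstract}
We consider the exclusion process on $\Z^2$ with a general finite-range kernel of non-zero mean, started from a shock between densities $0<\rho_-<\rho_+<1$ along a Lipschitz curve transversal to the drift. We prove that, up to time $T$ and up to powers of $\log T$:
\begin{enumerate}[(a)]
\item on time average, the shock has bounded thickness, and bounded length per unit length of the macroscopic front;
\item its displacement from the Rankine--Hugoniot position is at most of order $\sqrt T$.
\end{enumerate}
The hydrodynamic limit gives only $o(T)$ for the thickness and the displacement. No nearest-neighbour, gradient or symmetry condition is imposed, so that the totally asymmetric process is included. The proof applies a replacement estimate, uniform over perturbations of equilibrium, on a Whitney decomposition of space-time around the shock.
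\end{abstract}

\maketitle

\section{Introduction}
A shock is a discontinuity of a macroscopic density profile, and a basic question about a driven particle system is whether the discontinuity is still abrupt on the scale of the particles. In this paper, we answer this question for the asymmetric exclusion process in the plane, up to logarithmic factors.

\paragraph{Exclusion processes}Let $p\colon\Z^2\setminus\{0\}\to[0,\infty)$ have finite support. The exclusion process with kernel $p$ is the Markov process on $\{0,1\}^{\Z^2}$ with generator
\[
\cL F(\eta)=\sum_{z,e}p(e)\,q_e(\eta;z)\bigl(F(\eta^{z,z+e})-F(\eta)\bigr),\qquad q_e(\eta;z):=\eta(z)\bigl(1-\eta(z+e)\bigr),
\]
where $\eta^{z,z'}$ is $\eta$ with the values at $z$ and $z'$ exchanged. The Bernoulli product measures $\nu_\rho$ are stationary, see \cite[Chap.~VIII]{Lig85}. We write $m:=\sum_e p(e)e$ for the drift and $f(\rho):=\rho(1-\rho)$.

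\paragraph{Shocks}On the Euler scale, the density follows the entropy solution of
\[
\partial_t\rho+m\cdot\nabla f(\rho)=0
\]
by \cite{Rez91}, and local equilibrium holds at its continuity points by \cite{Lan93}. A jump from $\rho_-$ up to $\rho_+$ in the direction of $m$ is an entropic shock. It travels rigidly with the Rankine--Hugoniot velocity
\[
w:=(1-\rho_--\rho_+)\,m .
\]
These results confine the transition between the two densities at time $T$ to a layer of thickness $o(T)$, and do not describe the inside of that layer.

\paragraph{The problem of sharpness}For the nearest-neighbour process on $\Z$, the shock has bounded thickness when it is viewed from a second class particle \cite{FKS91,Fer92,DJLS93}, although its position fluctuates on the scale $\sqrt T$ \cite{FerFon94}. These results use the linear order of the particles or exact formulas. For finite-range kernels on $\Z$, sharp stationary fronts between the densities $0$ and $1$ were constructed in \cite{BraMou02}.

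In the plane, the shock is an interface rather than a point. Alexander, Cheng, Janowsky and Lebowitz \cite{ACJL92} studied it numerically and found fluctuations of order $T^{1/4}$, as expected for a thin interface driven by the noise of the bulk. On the rigorous side, Bramson and Liggett \cite{BraLig05} found stationary product fronts between the densities $0$ and $1$ for special kernels and directions, and shock measures on strips were studied in \cite{ABBS}. For a shock between intermediate densities on $\Z^2$, we are not aware of a published bound on the thickness better than $o(T)$.

\paragraph{Setting}Fix $0<\rho_-<\rho_+<1$. Let $(U_z)_{z\in\Z^2}$ be independent and uniform on $[0,1]$, and set $\xi^\pm_0(z):=\one\{U_z\le\rho_\pm\}$. All processes are run with the same Poisson clocks, which are independent of the initial data (the \emph{basic coupling}). Thus $\xi_t^\pm$ has law $\nu_{\rho_\pm}$ for every $t$.

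\begin{asm}
Let $T\ge2$ and $\alpha>0$.
\begin{itemize}
\item \emph{Kernel.} The support of $p$ is finite and generates $\Z^2$ as a group, and $m\ne0$.
\item \emph{Front.} The function $\psi\colon\R^2\to\R$ is $1$-Lipschitz, and $m\cdot\nabla\psi\ge\alpha$ a.e.
\item \emph{Initial shock.} The random configuration $\eta_0$ satisfies $\xi_0^-\le\eta_0\le\xi_0^+$. It equals $\xi_0^-$ on $\{\psi\le-\sqrt T\}$ and $\xi_0^+$ on $\{\psi\ge\sqrt T\}$.
\end{itemize}
\end{asm}

The main example is the product measure with density $\rho_-$ on $\{\psi<0\}$ and $\rho_+$ on $\{\psi\ge0\}$. The macroscopic front at time $t$ is the zero set of $\psi_t:=\psi(\cdot-wt)$. For $\Omega\subset\Z^2$, we glue the two equilibrium configurations by
\[
\xi_t^{\Omega}:=\xi_t^+\ \text{ on }\Omega,\qquad \xi_t^{\Omega}:=\xi_t^-\ \text{ on }\Z^2\setminus\Omega,
\]
and we denote by $|\partial_\Lambda\Omega|$ the number of nearest-neighbour bonds in $\Lambda$ with exactly one end in $\Omega$. Constants $c,C>0$ depend only on $p$, $\rho_\pm$ and $\alpha$.

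\paragraph{Main results}The first theorem says that $\eta_t$ is obtained from the two equilibrium configurations by gluing along a short boundary and changing few sites.

\begin{theorem}[Sharpness]\label{t:sharp}
There are random sets $\Omega_t\subset\Z^2$, determined by $(\xi^-_t,\eta_t,\xi^+_t)$, such that for every square $\Lambda$ of side at most $4T$,
\[
\frac1T\int_0^T\E\Bigl[\#\bigl\{z\in\Lambda:\eta_t(z)\ne\xi_t^{\Omega_t}(z)\bigr\}+|\partial_\Lambda\Omega_t|\Bigr]\dd t\le C\,T(\log T)^{270}.
\]
\end{theorem}

The factor $T$ on the right is the length of the macroscopic front in $\Lambda$. The second theorem locates the shock.

\begin{theorem}[Location]\label{t:loc}
For every square $\Lambda$ of side at most $4T$ and every $t\le T$,
\[
\sum_{z\in\Lambda}|\psi_t(z)|\;\PP\Bigl(\eta_t(z)\ne\xi_t^{\{\psi_t\ge0\}}(z)\Bigr)\le C\,T^2(\log T)^{270}.
\]
\end{theorem}

\paragraph{Applications}Theorem~\ref{t:sharp} has a consequence that does not refer to the coupling: at any resolution $r\ge\log T$, the observed thickness of the shock is $r$, up to logarithms. Let $\bar\eta^{\,r}_t(z)$ be the average of $\eta_t$ over $z+\{0,\dots,r-1\}^2$.

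\begin{corollary}\label{c:res}
Let $\delta>0$, $\log T\le r\le T$, and let $\Lambda$ be a square of side at most $2T$. Then
\[
\frac1T\int_0^T\E\,\#\Bigl\{z\in\Lambda:\ \min_\pm|\bar\eta^{\,r}_t(z)-\rho_\pm|>\delta\Bigr\}\dd t\le C_\delta\,r\,T(\log T)^{270}.
\]
\end{corollary}

For a straight front in any admissible direction, Theorem~\ref{t:loc} gives local equilibrium at a fixed site and a fixed time.

\begin{corollary}\label{c:le}
Let $\psi(x)=v\cdot x$ with $|v|=1$ and $v\cdot m\ge\alpha$, and let $\eta_0=\xi_0^{\{\psi\ge0\}}$. If $4\le|\psi_t(z)|\le t/2$, then
\[
\PP\Bigl(\eta_t(z)\ne\xi_t^{\{\psi_t\ge0\}}(z)\Bigr)\le \frac{C\,t(\log t)^{270}}{\psi_t(z)^2}.
\]
\end{corollary}

\paragraph{Comparisons with earlier methods}By concavity of $f$, an intermediate density carries more flux in the frame of the shock than $\rho_-$ and $\rho_+$ do. On the other hand, conservation of mass bounds the total excess flux from above. The qualitative form of this argument is classical in one dimension, see Andjel \cite{And86}. To make it quantitative, we must replace the microscopic current by a function of the local density, with a total error comparable to the length of the shock. We use three ingredients.
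\begin{itemize}
\item \textbf{Replacement.} We use the Feynman--Kac method of Kipnis, Olla and Varadhan \cite{KOV89}, together with a union bound over all ways of adding or removing $k$ particles. In a square of side $L$ with $k$ discrepancies, the error per unit time is a small multiple of $k$, plus $L$ times a power of $\log T$. In the plane, the latter terms sum over a Whitney decomposition to the length of the interface, up to logarithms.
\item \textbf{Length of the interface.} Abrupt transitions cost Dirichlet form, and gradual ones contain a large area of intermediate density. This bounds the length, in the spirit of Modica and Mortola \cite{ModMor77}.
\item \textbf{Small islands.} An island of one phase inside the other can have an area much larger than its perimeter. We show that it soon creates a comparable area of intermediate density. Here we use the microscopic form of Kruzhkov's entropy inequality, as in \cite{Rez91}, on all dyadic scales.
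\end{itemize}

One expects Theorem~\ref{t:sharp} to hold without the logarithms and without the time average, and the displacement of a straight front to be of order $T^{1/4}$. We do not prove these statements, and we have not optimised the exponent $270$. The counting argument in Proposition~\ref{p:global} is specific to two dimensions.

\paragraph{Organisation of the paper}Notation and standard estimates are collected in \S\ref{s:pre}. The excess flux is studied in \S\ref{s:flux}, and the geometry of the two phases in \S\ref{s:geo}. The theorems and their corollaries are proved in \S\ref{s:proof}.

\section{Preliminaries}\label{s:pre}

\subsection{Scales and conventions}
By enlarging $C$, we may assume that $T$ is large. Let $n$ and $\ell$ be the powers of two with $T\le n<2T$ and $(\log n)^6\le\ell<2(\log n)^6$, and set
\[
\kappa:=\ell^{-1/2},\qquad L_0:=\ell^9,\qquad \Delta:=\rho_+-\rho_- .
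\]
We use the following terms.
\begin{enumerate}[(a)]
\item A \emph{block} is a dyadic square of side $\ell$, and a \emph{cell} is a dyadic square of side $L_0$. For a square $Q$, the concentric square with $j$ times the side is $jQ$.
\item $\nabla_eG(z):=G(z+e)-G(z)$ and $\langle G,\zeta\rangle:=\sum_zG(z)\zeta(z)$. Also $\zeta(U):=\sum_{z\in U}\zeta(z)$.
\item A non-negative random variable is \emph{negligible} if its expectation is $O(n^{-A})$ for every $A$, uniformly in the deterministic squares and times on which it depends. Such variables are denoted by $\cN$. An event is negligible if its indicator is.
\item With $z_\Lambda$ the centre of $\Lambda$, let $\chi(x):=\exp\bigl(-(1+|x-z_\Lambda|^2/n^2)^{1/2}\bigr)$, and let $\chi_Q$ be its value at the centre of $Q$.
\end{enumerate}
Note that $\chi\ge c$ on $\Lambda$, $|\nabla\chi|\le\chi/n$ and $\sum_z\chi(z)\le Cn^2$. In particular, $\chi$ varies by a bounded factor on squares of side $O(n)$.

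\subsection{The basic coupling}
We add a third equilibrium process $\xi^\circ$, of density $\rho_\circ:=(\rho_-+\rho_+)/2$, built from the same variables $U_z$. We write $\cL$ also for the generator of the coupled system, and $(\cF_t)$ for its filtration. Each clock ring acts as an increasing map on configurations. Hence
\[
a_t:=\eta_t-\xi_t^-\ge0,\qquad b_t:=\xi_t^+-\eta_t\ge0,\qquad \xi^-_t\le\xi^\circ_t\le\xi^+_t .
\]
Let $u:=\eta\vee\xi^\circ-\xi^\circ$, so that $0\le u\le a$, and set
\[
j^a_e(z):=q_e(\eta;z)-q_e(\xi^-;z),\qquad j^u_e(z):=q_e(\eta\vee\xi^\circ;z)-q_e(\xi^\circ;z).
\]
Both are bounded in absolute value by $a(z)+a(z+e)$. An increasing map $M$ satisfies $M\eta\vee M\xi^\circ\le M(\eta\vee\xi^\circ)$. Therefore, for summable $G$,
\begin{equation}\label{e:kru}
\cL\langle G,a\rangle=\sum_ep(e)\langle\nabla_eG,j^a_e\rangle,\qquad
\cL\langle G,u\rangle\le\sum_ep(e)\langle\nabla_eG,j^u_e\rangle\quad\text{if }G\ge0 .
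\end{equation}

\begin{lem}[Finite speed]\label{l:speed}
Let $Q$ be a square of side $L\in[L_0,n]$, and $I$ a time interval of length at most $L/\ell$. Outside a negligible event, any two coupled processes that agree on $3Q$ at the beginning of $I$ agree on $2Q$ throughout $I$.
\end{lem}
\begin{proof}
Otherwise there is a path of $j=\lceil cL\rceil$ jumps, ending in $2Q$, whose clocks ring in succession during $I$. The expected number of such paths is at most $CL^2(CL/\ell)^j/j!$.
\end{proof}

\subsection{Equilibrium estimates}
Let $\nu=\nu_\rho$ with $0<\rho<1$. For a square $U$, set
\[
\cD_U(g):=\sum_{z,z'\in U,\ |z-z'|=1}\int\bigl(g(\zeta^{z,z'})-g(\zeta)\bigr)^2\dd\nu ,
\]
and let $\cD$ be the same sum over $\Z^2$. Let $\pi_U$ be the conditional expectation given $\zeta(U)$ and the configuration outside $U$. The spectral gap of symmetric exclusion \cite{Qua92,LuYau93} gives, for $U$ of side $s$,
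\begin{equation}\label{e:gap}
\|g-\pi_Ug\|_{L^2(\nu)}^2\le Cs^2\,\cD_U(g).
\end{equation}

Every nearest-neighbour transposition is a product of boundedly many transpositions along the support of $p$. Hence $-\int g\,\cL g\dd\nu\ge c_0\cD(g)$ for some $c_0>0$. The Feynman--Kac bound \cite[App.~1, \S7]{KipLan99}, which does not require reversibility, then reads as follows. If $\zeta_t$ is the stationary process with law $\nu$, and the $V_t$ are uniformly bounded functions of a fixed finite set of sites, then
\begin{equation}\label{e:FK}
\log\E_\nu\exp\Bigl(\int_IV_t(\zeta_t)\dd t\Bigr)\le\int_I\ \sup_{\|g\|_{L^2(\nu)}=1}\Bigl\{\int V_t\,g^2\dd\nu-c_0\cD(g)\Bigr\}\dd t .
\end{equation}

A block $B$ is \emph{typical} at time $t$ if, for each $\xi\in\{\xi^-_t,\xi^\circ_t,\xi^+_t\}$ and each $e$ in the support of $p$, the averages of $\xi(z)$ and $q_e(\xi;z)$ over $B$ and over $3B$ are within $\kappa$ of their means. By the bounded differences inequality, this fails with probability at most $Ce^{-c\ell}$, which is negligible.

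\subsection{Colours}
For a block $B$, let $a_B$ and $b_B$ be the averages of $a_t$ and $b_t$ over $3B$. If $B$ is typical, then $|a_B+b_B-\Delta|\le2\kappa$.

\begin{defs}\label{d:col}
At time $t$, a block has \emph{colour} $+$ if $a_B>b_B$, and colour $-$ otherwise. The set $\Omega_t$ is the union of the blocks of colour $+$. A cell $D$ is \emph{mixed} if $3D$ contains blocks of both colours. The \emph{transition area} in a set $U$ and the \emph{coarse length} are
\[
X_t(U):=\sum_{B\subset U}\chi_B\,\ell^2\,(a_B\wedge b_B),\qquad
P_t:=L_0\sum_{D\ \mathrm{mixed}}\chi_D .
\]
We write $X_t:=X_t(\Z^2)$. For a dyadic square $Q$, the \emph{number of discrepancies} is
\[
k_t(Q):=a_t(3Q)\wedge b_t(3Q).
\]
\end{defs}

\section{The Excess Flux}\label{s:flux}

\subsection{The balance of mass}
Fix a smooth probability density $\vartheta$ supported in $[-1,1]$, and let $\vartheta_r:=r^{-1}\vartheta(\cdot/r)$. Define
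\[
\phi:=\psi*(\vartheta_{\ell^2}\otimes\vartheta_{\ell^2})*\one_{[-1/2,1/2]^2},\qquad\phi_t:=\phi(\cdot-wt).
\]
Then $|\phi-\psi|\le2\ell^2$, $|\nabla\phi|\le1$, $|\nabla^2\phi|\le C\ell^{-2}$ and $m\cdot\nabla\phi\ge\alpha$. Integration along lines parallel to $m$ gives
\begin{equation}\label{e:layer}
\sum_z\chi(z)\one\{|\phi_t(z)|\le h\}\le Cnh,\qquad h\ge1 .
\end{equation}
The weighted current across the moving level sets of $\phi_t$ is
\[
J_t(\zeta;z):=\chi(z)\Bigl(\partial_t\phi_t(z)\,\zeta(z)+\sum_ep(e)\nabla_e\phi_t(z)\,q_e(\zeta;z)\Bigr).
\]
Let $\bar J^\pm_t(z)$ be its mean under $\nu_{\rho_\pm}$. By the choice of $w$,
\[
\bar J_t^+-\bar J_t^-=\bigl(f(\rho_+)-f(\rho_-)\bigr)\chi\,\beta_t,\qquad \beta_t:=\sum_ep(e)\nabla_e\phi_t-m\cdot\nabla\phi_t=O(\ell^{-2}).
\]

The function $\beta_t$ is the discrete divergence of a bounded field. Indeed, this is clear for $\nabla_e\phi$ minus the corresponding integer combination of the two coordinate differences of $\phi$. Moreover, owing to the last convolution factor, $\partial_i\phi$ is the $i$-th coordinate difference of a function that differs from $\phi$ by $O(1)$. Summation by parts and \eqref{e:layer} thus give, for a square $Q$ of side $L\le n$,
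\begin{equation}\label{e:RH}
\Bigl|\sum_{z\in Q}(\bar J^+_t-\bar J^-_t)(z)\Bigr|\le C\chi_QL,\qquad
\Bigl|\sum_{z:\,\phi_t(z)\ge0}(\bar J^+_t-\bar J^-_t)(z)\Bigr|\le Cn .
\end{equation}

We define the \emph{excess flux} and the \emph{moment of the misplaced mass} by
\[
F_t:=\sum_z\bigl(J_t(\eta_t;z)-\bar J^-_t(z)\bigr),\qquad
W_t:=\langle\chi\phi_t^-,a_t\rangle+\langle\chi\phi_t^+,b_t\rangle ,
\]
where $\phi^\pm_t\ge0$ are the positive and negative parts of $\phi_t$.

\begin{prop}[Balance]\label{p:bal}
For $0\le t\le n$,
\[
\E W_t+\int_0^t\E F_s\dd s\le Cn^2+\frac Cn\int_0^t\E W_s\dd s .
\]
\end{prop}
\begin{proof}
By the assumption on $\eta_0$ and \eqref{e:layer}, we have $W_0\le Cn^2$. Let $\sigma(z)\in\{+,-\}$ be the sign of $\phi_t(z)$, with $+$ at zero. Since
\[
\E W_t=-\E\langle\chi\phi_t,\eta_t\rangle+\sum_z\chi\,\phi_t\,\rho_{\sigma(z)},
\]
we obtain, for almost every $t$,
\[
\frac{\mathrm d}{\mathrm dt}\E W_t=-\sum_z\E J_t(\eta_t;z)-\sum_{z,e}p(e)\,\phi_t(z+e)\nabla_e\chi(z)\,\E q_e(\eta_t;z)+\sum_z\chi\,\partial_t\phi_t\,\rho_{\sigma(z)} .
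\]
In the second sum, replace $\eta_t$ by $\xi_t^{\sigma(z)}$, so that the expectation becomes $f(\rho_{\sigma(z)})$. As $|\nabla_e\chi|\le C\chi/n$, the error is at most $C(1+\E W_t/n)$; the sites with $|\phi_t|\le C$ are handled by \eqref{e:layer}. Up to this error, the derivative equals
\[
-\sum_z\bigl(\E J_t(\eta_t;z)-\bar J_t^{\sigma(z)}(z)\bigr)-\sum_{z,e}p(e)\nabla_e(\chi\phi_t)(z)\,f(\rho_{\sigma(z)}).
\]
The first term is $-\E F_t+O(n)$ by \eqref{e:RH}. After summation by parts, the second involves only sites with $|\phi_t|\le C$, so it is $O(n)$ by \eqref{e:layer}.
\end{proof}

\subsection{A lower bound in one space-time box}

\begin{prop}[Local flux bound]\label{p:local}
Let $Q$ be a dyadic square of side $L\in[L_0,n]$, let $\tau:=L/\ell$, and let $I=[t_0,t_0+\tau)$ with $t_0\ge0$. Then
\[
\int_I\sum_{z\in Q}\bigl(J_t(\eta_t;z)-\bar J_t^-(z)\bigr)\dd t\ \ge\ c\int_IX_t(Q)\dd t-C\chi_Q\,\tau\bigl(\kappa\,k_{t_0}(Q)+\ell^7L\bigr)-\chi_Q\cN .
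\]
\end{prop}
\begin{proof}
For a block $B$, the function $J_{t,B}:=\sum_{z\in B}J_t(\cdot\,;z)$ depends only on the sites of $3B$. Set
\[
\Phi_{t,B}:=\pi_{3B}J_{t,B},\qquad V_t:=\chi_Q^{-1}\sum_{B\subset Q}(J_{t,B}-\Phi_{t,B}).
\]

\emph{Step 1: replacement in equilibrium.} Each summand $V_{t,B}$ of $V_t$ satisfies $|V_{t,B}|\le C\ell^2$ and $\pi_{3B}V_{t,B}=0$. For $\nu=\nu_{\rho_\pm}$ and $\|g\|_{L^2(\nu)}=1$, \eqref{e:gap} gives
\[
\Bigl|\int V_{t,B}\,g^2\dd\nu\Bigr|=\Bigl|\int V_{t,B}\bigl(g^2-(\pi_{3B}g)^2\bigr)\dd\nu\Bigr|\le C\ell^3\,\cD_{3B}(g)^{1/2}.
\]
There are $(L/\ell)^2$ blocks, and $\sum_B\cD_{3B}\le9\cD$. Hence, by \eqref{e:FK} with $\lambda:=\ell/\tau$,
\begin{equation}\label{e:exp}
\log\E_\nu\exp\Bigl(\pm\lambda\int_IV_t(\zeta_t)\dd t\Bigr)\le C\tau\lambda^2\ell^4L^2=C\ell^7L .
\end{equation}

\emph{Step 2: uniformity over perturbations.} For $S\subset3Q$, let $\zeta^S$ be the coupled process started at time $t_0$ from $\xi^-_{t_0}\vee\one_S$. Its law has density at most $\rho_-^{-|S|}$ with respect to that of the stationary process. By \eqref{e:exp}, the probability that
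\begin{equation}\label{e:unif}
\Bigl|\int_IV_t(\zeta^S_t)\dd t\Bigr|\le\tau\bigl(\kappa|S|+\ell^7L\bigr)
\end{equation}
fails for some $S\subset3Q$ is at most
\[
2\sum_{k\ge0}(9L^2/\rho_-)^k\exp\bigl(-\ell^{1/2}k-\ell^8L+C\ell^7L\bigr).
\]
This is negligible, since $\ell^{1/2}\ge(\log n)^3$.

We apply \eqref{e:unif} to $S=\varnothing$ and to $S=\{z\in3Q:a_{t_0}(z)=1\}$. For the latter set, Lemma~\ref{l:speed} gives $\zeta^S=\eta$ on $2Q$ throughout $I$, outside a negligible event. Moreover, $\zeta^S-\xi^-$ has $|S|$ particles at all times. Thus, outside a negligible event,
\begin{equation}\label{e:rep}
\Bigl|\int_I\bigl(V_t(\eta_t)-V_t(\xi^-_t)\bigr)\dd t\Bigr|\le2\tau\bigl(\kappa\,a_{t_0}(3Q)+\ell^7L\bigr),\qquad \sup_{t\in I}a_t(2Q)\le a_{t_0}(3Q).
\end{equation}

\emph{Step 3: concavity.} Let $\gamma_B:=\sum_{z\in B}\chi\,m\cdot\nabla\phi_t$, so that $c\chi_B\ell^2\le\gamma_B\le C\chi_B\ell^2$. If $\zeta$ has density $y$ in $3B$, then $\pi_{3B}q_e=f(y)\,9\ell^2/(9\ell^2-1)$. Hence
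\[
\Phi_{t,B}(\zeta)=\gamma_B\bigl((1+\epsilon)f(y)-(1-\rho_--\rho_+)y\bigr),
\]
where $\epsilon=O(\ell^{-2})$ does not depend on $y$. Let $y$ and $y_\pm$ be the densities of $\eta_t$ and $\xi_t^\pm$ in $3B$, so that $y=y_-+a_B=y_+-b_B$. For a typical block,
\begin{align*}
\Phi_{t,B}(\eta_t)-\Phi_{t,B}(\xi^-_t)&=\gamma_B\,a_B\bigl(\rho_-+\rho_+-y-y_-+O(\ell^{-2})\bigr)\\
&=\gamma_B\,a_B\bigl(b_B+O(\kappa)\bigr)\ \ge\ \chi_B\ell^2\bigl(c\,(a_B\wedge b_B)-C\kappa a_B\bigr).
\end{align*}
Summing over $B\subset Q$ and using \eqref{e:rep}, we get
\begin{multline*}
\int_I\sum_{z\in Q}\bigl(J_t(\eta_t;z)-J_t(\xi^-_t;z)\bigr)\dd t\\
\ge c\int_IX_t(Q)\dd t-C\chi_Q\tau\bigl(\kappa\,a_{t_0}(3Q)+\ell^7L\bigr)-\chi_Q\cN .
\end{multline*}
The same inequality holds with $\xi^+$ and $b$ in place of $\xi^-$ and $a$. For this, remove the particles in $S$ from $\xi^+_{t_0}$ in Step 2, and use $\Phi_{t,B}(\eta_t)-\Phi_{t,B}(\xi^+_t)=\gamma_Bb_B(a_B+O(\kappa))$.

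\emph{Step 4: centring.} For each $t$, the bounded differences inequality gives
\[
\Bigl|\sum_{z\in Q}\bigl(J_t(\xi^\pm_t;z)-\bar J_t^\pm(z)\bigr)\Bigr|\le\chi_Q(L\log n+\cN).
\]
By \eqref{e:RH}, we may replace $\bar J^+$ by $\bar J^-$ at a cost $C\chi_QL$. The better of the two inequalities of Step 3 now gives the statement.
\end{proof}

\section{Geometry of the Two Phases}\label{s:geo}

\subsection{The number of mixed cells}

\begin{prop}[Coarse length]\label{p:per}
For $0\le t\le n$,
\[
\int_0^t\E P_s\dd s\le\frac C{L_0}\int_0^t\E X_s\dd s+Cn^2L_0^4 .
\]
\end{prop}
\begin{proof}
Call a cell $D$ \emph{irregular} if, for some block $B\subset3D$, the densities of $\eta$ in $3B$ and in $5D$ differ by more than $\Delta/20$. Denote this event by $A_D$.

Suppose that $D$ is mixed and not irregular, and that all blocks of $3D$ are typical. The density of $\eta$ in $3B$ is at least $\rho_\circ-\kappa$ for one block $B\subset3D$, and at most $\rho_\circ+\kappa$ for another. It is therefore within $\Delta/10+\kappa$ of $\rho_\circ$ for all of them. Thus $a_B\wedge b_B\ge\Delta/4$ for every $B\subset D$, and $X_s(D)\ge c\chi_DL_0^2$. It follows that
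\begin{equation}\label{e:irr}
P_s\le\frac C{L_0}X_s+L_0\sum_D\chi_D\one_{A_D}(\eta_s)+\cN .
\end{equation}

Let $Q$ be a dyadic square of side $n$, let $I$ be a time interval of length $n/\ell$, and set $V:=\sum_{D\subset Q}\one_{A_D}$ and $\nu:=\nu_{1/2}$. Hoeffding's inequality for sampling without replacement gives $\pi_{5D}\one_{A_D}\le e^{-\ell}$. By \eqref{e:gap}, for $\|g\|_{L^2(\nu)}=1$,
\[
\int\one_{A_D}\,g^2\dd\nu\le2\|g-\pi_{5D}g\|^2_{L^2(\nu)}+2e^{-\ell}\le CL_0^2\,\cD_{5D}(g)+2e^{-\ell}.
\]
Hence, for $\lambda:=cL_0^{-2}$ with $c$ small, \eqref{e:FK} gives $\log\E_\nu\exp(\lambda\int_IV(\zeta_s)\dd s)\le1$.

At the beginning of $I$, start a coupled process $\zeta$ from $\eta$ on $3Q$ and from an independent sample of $\nu$ elsewhere. Its law has density at most $2^{9n^2}$ with respect to that of the stationary process. By Jensen's inequality, $\lambda\,\E\int_IV(\zeta_s)\dd s\le Cn^2$. By Lemma~\ref{l:speed}, therefore, $\E\int_IV(\eta_s)\dd s\le Cn^2L_0^2$. We sum over the $\ell$ intervals covering $[0,n]$, and over $Q$ with the weights $\chi_Q$, whose sum is bounded. Together with \eqref{e:irr} and $\ell\le L_0$, this proves the statement.
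\end{proof}

\subsection{Small islands}
Let $\varepsilon>0$ be a small constant, to be fixed in the next proof.

\begin{defs}\label{d:clean}
A dyadic square $Q$ of side $L\in[L_0,n]$ is \emph{clean} at time $t$ if $5Q$ contains at most $\varepsilon L/(\ell L_0)$ mixed cells.
\end{defs}

A clean square may contain islands of the minority colour. The next proposition bounds their area by the transition area at slightly later times.

\begin{prop}[Clean squares]\label{p:clean}
Let $Q$ be a dyadic square of side $L\in[L_0,n]$, and $\tau:=L/\ell$. On the event that $Q$ is clean at time $t_0$,
\[
\chi_Q\,k_{t_0}(Q)\le C\sum_r\E\Bigl[X_{t_0}(5Q)+X_{t_0+r}(5Q)+\frac1r\int_0^rX_{t_0+s}(5Q)\dd s\Bigm|\cF_{t_0}\Bigr]+\chi_Q\cN ,
\]
where $r$ runs over the powers of two in $[1,\tau]$.
\end{prop}
\begin{proof}
We count time from $t_0$ and write $\E_0$ for the conditional expectation. After exchanging the coordinates if necessary, $m_1\ne0$.

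\emph{Step 1: the majority colour.} Let $S\subset\R$ be the projection of the mixed cells of $5Q$ on the first axis. Since $Q$ is clean, some row of cells in $5Q$ contains no mixed cell. Adjacent cells that are not mixed have the same colour, and every column of cells meets that row. Hence all blocks of $5Q$ that do not project into $S$ have the same colour. We may assume that it is $-$. Indeed, exchanging particles and holes reflects $p$ and exchanges $a$ and $b$, and $\psi$ plays no role in this proof.

Let $\omega$ be the convolution of $\one_{3Q}$ with $\tau^{-2}\exp\bigl(-(1+|x|^2/\tau^2)^{1/2}\bigr)$. Then $\omega\le C$, $\omega\ge c$ on $3Q$, and $|\nabla^i\omega|\le C\tau^{-i}\omega$ for $i\le3$. Also $\sum_{z\notin5Q}\omega(z)\le Cn^2e^{-c\ell}$. Set $K_s:=\langle\omega,a_s\rangle$. It suffices to bound $K_0$. By \eqref{e:kru}, $\cL K\le CK/\tau$, so
\begin{equation}\label{e:K}
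\E_0K_s\le CK_0,\qquad0\le s\le\tau .
\end{equation}
Define the errors
\[
\epsilon_B:=\ell^2\bigl(a_B\wedge b_B+\kappa a_B+\one\{B\text{ is not typical}\}\bigr),\qquad \cE_s:=\sum_B\omega_B\,\epsilon_B ,
\]
evaluated at time $s$, where $\omega_B$ is the value of $\omega$ at the centre of $B$. Then
\begin{equation}\label{e:E}
\cE_s\le C\chi_Q^{-1}X_s(5Q)+C\kappa K_s+\cN .
\end{equation}

\emph{Step 2: block sums.} Let $\theta_B$ be $1$ or $0$ according as $B$ has colour $+$ or $-$. On $3B$, the configuration $\eta$ differs from $\xi^+$, respectively $\xi^-$, at $9\ell^2(a_B\wedge b_B)$ sites. The functions $a,u,j^a_e,j^u_e$ vanish where $\eta=\xi^-$. Where $\eta=\xi^+$, they are differences of the equilibrium functions in the definition of a typical block. Since $\theta_B\le Ca_B$ for typical $B$, we obtain, with errors $O(\epsilon_B)$ in each case,
\begin{equation}\label{e:blocks}
\begin{aligned}
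a(B)&\approx\theta_B\Delta\ell^2,& j^a_e(B)&\approx(1-\rho_--\rho_+)\,\theta_B\Delta\ell^2,\\
2u(B)&\approx\theta_B\Delta\ell^2,\quad& 2j^u_e(B)&\approx\bigl(1-\rho_--\rho_+-\tfrac\Delta2\bigr)\,\theta_B\Delta\ell^2 .
\end{aligned}
\end{equation}
Thus $a$ and $2u$ have nearly the same density, but different velocities $w$ and $w-\frac\Delta2m$.

\emph{Step 3: an estimate on one scale.} Let $L_0\le r\le\tau$, and set
\[
\bar\cE_r:=\E_0\Bigl[\cE_0+\cE_r+\frac1r\int_0^r\cE_s\dd s\Bigr].
\]
Let $g\colon\R\to\R$ be a smooth function, known at time $0$, with $|g^{(i)}|\le Cr^{1-i}$ for $0\le i\le3$. We claim that
\begin{equation}\label{e:scale}
\Bigl|\sum_zg'(z_1)\,\omega(z)\,a_0(z)\Bigr|\le C\bar\cE_r+C\frac r\tau K_0 .
\end{equation}

Take $G(x):=(Cr\pm g(x_1))\,\omega(x)\ge0$ and $H:=m\cdot\nabla G$. Write $G_s:=G(\cdot-ws)$ and $H_s:=H(\cdot-ws)$. For $s\le r$ we have $|\nabla^iG_s|\le Cr^{1-i}\omega$ for $i\le3$. As $\ell/r\le\kappa$, we may replace $\nabla_e$ by $e\cdot\nabla$ and freeze the test functions and their gradients on each block; the resulting errors are covered by the terms $\kappa a_B$ in $\epsilon_B$. Then \eqref{e:kru} and \eqref{e:blocks} give
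\begin{align*}
|\langle G_s,2u_s-a_s\rangle|&\le Cr\,\cE_s,\\
(\partial_s+\cL)\langle G_s,2u_s-a_s\rangle&\le-\tfrac\Delta2\langle H_s,a_s\rangle+C\cE_s,\\
|(\partial_s+\cL)\langle H_s,a_s\rangle|&\le C\cE_s/r .
\end{align*}
By Dynkin's formula, the first two lines give $\int_0^r\E_0\langle H_s,a_s\rangle\dd s\le Cr\bar\cE_r$. The third gives $\langle H,a_0\rangle\le\E_0\langle H_s,a_s\rangle+C\bar\cE_r$ for $s\le r$. Hence $\langle H,a_0\rangle\le C\bar\cE_r$. Since $H=\pm m_1g'\omega+O(r\omega/\tau)$, the two choices of sign prove \eqref{e:scale}.

\emph{Step 4: summation over scales.} By Step 1,
\begin{equation}\label{e:off}
\sum_{z:\,z_1\notin S}\omega(z)a_0(z)\le C\cE_0+\cN .
\end{equation}
If $S$ is empty, this and \eqref{e:E} complete the proof. Otherwise $\varepsilon\tau\ge L_0$. Let $R$ be the power of two with $\sqrt\varepsilon\,\tau\le R<2\sqrt\varepsilon\,\tau$, so that $L_0\le R\le\tau$. Let $S'$ be the $L_0$-neighbourhood of $S$, which has measure at most $3\varepsilon\tau$, and set $h_r:=\one_{S'}*\vartheta_r$. Then
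\[
\one_S\le h_{L_0}=h_R+\sum_{L_0\le r<R}(h_r-h_{2r}),\qquad h_R\le C\varepsilon\tau/R\le C\sqrt\varepsilon ,
\]
where $r$ runs over powers of two. Each $h_r-h_{2r}$ is the derivative of a function $g$ allowed in Step 3, namely the convolution of $\one_{S'}$ with the compactly supported primitive of $\vartheta_r-\vartheta_{2r}$. By \eqref{e:scale} and \eqref{e:off},
\[
K_0\le C\cE_0+C\sum_{L_0\le r<R}\bar\cE_r+C\sqrt\varepsilon\,K_0+\cN ,
\]
with $C$ independent of $\varepsilon$. Insert \eqref{e:E} and \eqref{e:K}. The total coefficient of $K_0$ on the right is then at most $C(\sqrt\varepsilon+\kappa\log n)$. We fix $\varepsilon$ so that this is at most $1/2$ for large $n$, and the statement follows.
\end{proof}

\section{Sharpness and Location of the Shock}\label{s:proof}

\subsection{The Whitney decomposition}
We now combine the local estimates.

\begin{prop}[Global flux bound]\label{p:global}
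For $0\le t\le n$,
\[
\int_0^t\E F_s\dd s\ge c\int_0^t\E X_s\dd s-Cn^2L_0^5 .
\]
\end{prop}
\begin{proof}
Write $\cX:=\int_0^t\E X_s\dd s$, $\cP:=\int_0^t\E P_s\dd s$ and $\tau_L:=L/\ell$. Let $\Theta$ be uniform on $[0,\tau_n)$ and independent of the processes. For a power of two $L\in[L_0,n]$, a \emph{box of scale $L$} is a product $Q\times I$, where $Q$ is a dyadic square of side $L$ and $I=[t_I,t_I+\tau_L)$ with $t_I\in\Theta+\tau_L\Z$. The boxes are nested, and each box of scale $2L$ has eight children. The random shift ensures that, for a deterministic $g\ge0$ and $0\le s\le\tau_L$,
\begin{equation}\label{e:shift}
\E\sum_{I\subset[0,t]}\tau_L\,g(t_I+s)\le\int_0^tg ,
\end{equation}
where the sum is over the intervals of scale $L$.

A box is \emph{good} if $I\subset[0,t]$ and $Q$ is clean at time $t_I$. We \emph{select} the maximal good boxes, and also the boxes of scale $L_0$ with $I\subset[0,t]$ that lie in no good box. The selected boxes partition $\Z^2\times[0,t]$, except for a set of times of length at most $2\tau_{L_0}$. On that set we use $|F_s|+X_s\le Cn^2$.

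The weighted negligible terms of Propositions~\ref{p:local} and~\ref{p:clean}, summed over all boxes with $I\subset[0,t]$, remain negligible. We may therefore apply these propositions to the randomly selected boxes. Proposition~\ref{p:local} gives
\begin{equation}\label{e:sum}
\int_0^t\E F_s\dd s\ge c\cX-C\kappa\,\Sigma_1-C\ell^7\,\Sigma_2-Cn^2L_0 ,
\end{equation}
where
\[
\Sigma_1:=\E\sum_{\rm selected}\chi_Q\tau_L\,k_{t_I}(Q),\qquad\Sigma_2:=\E\sum_{\rm selected}\chi_Q\tau_LL .
\]

\emph{The sum $\Sigma_1$.} For the good boxes, use Proposition~\ref{p:clean} and \eqref{e:shift}. At each scale the squares $5Q$ have bounded overlap, and there are $O(\log n)$ values of each of $L$ and $r$. Hence these boxes contribute at most $C(\log n)^2\cX+C$. A selected box that is not good has scale $L_0$, has a mixed cell in $5Q$ at time $t_I$, and satisfies $k_{t_I}(Q)\le9L_0^2$. By \eqref{e:shift}, such boxes contribute at most $CL_0\cP$. Thus
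\[
\Sigma_1\le C\bigl((\log n)^2\cX+L_0\cP+1\bigr).
\]

\emph{The sum $\Sigma_2$.} The boxes of scale $n$ contribute at most $Cn^2$. Every other selected box has a parent that meets $[0,t]$ and is not good. It suffices to sum $\chi_Q\tau_LL$ over such parents. At scale $L$, at most two intervals meet $[0,t]$ without being contained in it, and their boxes contribute at most $C(n/L)^2\tau_LL\le Cn^2$. For the remaining parents, $Q$ is not clean at time $t_I$, so
\[
\chi_QL\le C\ell L_0\sum_{D\subset5Q,\ D\ \rm mixed}\chi_D .
\]
By \eqref{e:shift}, they contribute at most $C\ell\cP$ at each scale. Thus
\[
\Sigma_2\le C\log n\,(n^2+\ell\cP).
\]

Finally, $\cP\le C\cX/L_0+Cn^2L_0^4$ by Proposition~\ref{p:per}. Since $L_0=\ell^9$, the right-hand side of \eqref{e:sum} is at least
\[
\Bigl(c-C\kappa(\log n)^2-C\frac{\log n}{\ell}\Bigr)\cX-Cn^2L_0^5 .
\]
As $\kappa\le(\log n)^{-3}$, the bracket is at least $c/2$ for large $n$.
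\end{proof}

\subsection{The proofs of Theorems \ref{t:sharp} and \ref{t:loc}}
By Propositions~\ref{p:bal} and~\ref{p:global}, for all $t\le n$,
\[
\E W_t+c\int_0^t\E X_s\dd s\le Cn^2L_0^5+\frac Cn\int_0^t\E W_s\dd s .
\]
Since $L_0^5=\ell^{45}\le C(\log T)^{270}$, Gr\"onwall's inequality gives
\begin{equation}\label{e:final}
\sup_{t\le n}\E W_t+\int_0^n\E X_s\dd s\le CT^2(\log T)^{270}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
Take $\Omega_t$ from Definition~\ref{d:col}. In a block $B$, the configurations $\eta_t$ and $\xi_t^{\Omega_t}$ differ at no more than $9\ell^2(a_B\wedge b_B)$ sites. Hence they differ at no more than $CX_t$ sites of $\Lambda$.

Let $B$ and $B'$ be adjacent blocks of colours $+$ and $-$, with $B$ typical. Since $B\subset3B\cap3B'$,
\[
9\ell^2\bigl(a_B\wedge b_B+a_{B'}\wedge b_{B'}\bigr)=9\ell^2(b_B+a_{B'})\ge a_t(B)+b_t(B)\ge\Delta\ell^2/2 .
\]
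Such a pair accounts for $\ell$ boundary bonds, so $|\partial_\Lambda\Omega_t|\le CX_t/\ell+\cN$. The theorem now follows from \eqref{e:final}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:loc}]
Where $|\psi_t|\ge4\ell^2$, the functions $\psi_t$ and $\phi_t$ have the same sign, and $|\psi_t|\le2|\phi_t|$. These sites contribute at most $C\,\E W_t$. By \eqref{e:layer}, the other sites contribute at most $Cn\ell^4$. We conclude by \eqref{e:final}.
\end{proof}

\subsection{The proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{c:res}]
Let $U_z:=z+\{0,\dots,r-1\}^2$. Since $r\ge\log T$, the densities of $\xi^\pm_t$ in $U_z$ are within $\delta/2$ of $\rho_\pm$, except with probability at most $C_\delta T^{-2}$. If this holds and $z$ is counted in the statement, then $a_t(U_z)\wedge b_t(U_z)\ge\delta r^2/2$. On the other hand, by the isoperimetric inequality in a square,
\begin{align*}
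a_t(U_z)\wedge b_t(U_z)&\le\#\bigl\{z'\in U_z:\eta_t(z')\ne\xi_t^{\Omega_t}(z')\bigr\}+\bigl(|U_z\cap\Omega_t|\wedge|U_z\setminus\Omega_t|\bigr)\\
&\le\#\bigl\{z'\in U_z:\eta_t(z')\ne\xi_t^{\Omega_t}(z')\bigr\}+Cr\,|\partial_{U_z}\Omega_t| .
\end{align*}
Every site and every bond lies in at most $r^2$ of the squares $U_z$. Sum over $z\in\Lambda$, and apply Theorem~\ref{t:sharp} to a square of side $4T$ containing all of them.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:le}]
By attractiveness and translation invariance, $\E\eta_t(z)$ is a non-decreasing function of $v\cdot z$. The probability in the statement equals $\E\eta_t(z)-\rho_-$ if $\psi_t(z)<0$, and $\rho_+-\E\eta_t(z)$ otherwise. On each side of the front, it is therefore non-increasing in $h:=|\psi_t(z)|$.

Apply Theorem~\ref{t:loc} with $T=t$ and with $\Lambda$ the square of side $4t$ centred at $wt$. For $4\le h\le t/2$, this square contains at least $cth$ sites $z'$ on the same side as $z$ with $h/2\le|\psi_t(z')|\le h$. Hence $cth^2$ times the probability at $z$ is at most $Ct^2(\log t)^{270}$.
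\end{proof}

\begin{thebibliography}{ACJL92}

\bibitem[ACJL92]{ACJL92}
F.~J. Alexander, Z.~Cheng, S.~A. Janowsky and J.~L. Lebowitz.
Shock fluctuations in the two-dimensional asymmetric simple exclusion process.
\emph{J. Stat. Phys.} 68 (1992), 761--785.

\bibitem[ABBS21]{ABBS}
G.~Amir, C.~Bahadoran, O.~Busani and E.~Saada.
Invariant measures for multilane exclusion process.
arXiv:2105.12974.

\bibitem[And86]{And86}
E.~D. Andjel.
Convergence to a non extremal equilibrium measure in the exclusion process.
\emph{Probab. Theory Related Fields} 73 (1986), 127--134.

\bibitem[BL05]{BraLig05}
M.~Bramson and T.~M. Liggett.
Exclusion processes in higher dimensions: stationary measures and convergence.
\emph{Ann. Probab.} 33 (2005), 2255--2313.

\bibitem[BM02]{BraMou02}
M.~Bramson and T.~Mountford.
Stationary blocking measures for one-dimensional nonzero mean exclusion processes.
\emph{Ann. Probab.} 30 (2002), 1082--1130.

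\bibitem[DJLS93]{DJLS93}
B.~Derrida, S.~A. Janowsky, J.~L. Lebowitz and E.~R. Speer.
Exact solution of the totally asymmetric simple exclusion process: shock profiles.
\emph{J. Stat. Phys.} 73 (1993), 813--842.

\bibitem[Fer92]{Fer92}
P.~A. Ferrari.
Shock fluctuations in asymmetric simple exclusion.
\emph{Probab. Theory Related Fields} 91 (1992), 81--101.

\bibitem[FF94]{FerFon94}
P.~A. Ferrari and L.~R.~G. Fontes.
Shock fluctuations in the asymmetric simple exclusion process.
\emph{Probab. Theory Related Fields} 99 (1994), 305--319.

\bibitem[FKS91]{FKS91}
P.~A. Ferrari, C.~Kipnis and E.~Saada.
Microscopic structure of travelling waves in the asymmetric simple exclusion process.
\emph{Ann. Probab.} 19 (1991), 226--244.

\bibitem[KL99]{KipLan99}
C.~Kipnis and C.~Landim.
\emph{Scaling Limits of Interacting Particle Systems}.
Springer, 1999.

\bibitem[KOV89]{KOV89}
C.~Kipnis, S.~Olla and S.~R.~S. Varadhan.
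Hydrodynamics and large deviation for simple exclusion processes.
\emph{Comm. Pure Appl. Math.} 42 (1989), 115--137.

\bibitem[Lan93]{Lan93}
C.~Landim.
Conservation of local equilibrium for attractive particle systems on $\Z^d$.
\emph{Ann. Probab.} 21 (1993), 1782--1808.

\bibitem[Lig85]{Lig85}
T.~M. Liggett.
\emph{Interacting Particle Systems}.
Springer, 1985.

\bibitem[LY93]{LuYau93}
S.~L. Lu and H.-T. Yau.
Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics.
\emph{Comm. Math. Phys.} 156 (1993), 399--433.

\bibitem[MM77]{ModMor77}
L.~Modica and S.~Mortola.
Un esempio di $\Gamma^-$-convergenza.
\emph{Boll. Un. Mat. Ital. B} (5) 14 (1977), 285--299.

\bibitem[Qua92]{Qua92}
J.~Quastel.
Diffusion of color in the simple exclusion process.
\emph{Comm. Pure Appl. Math.} 45 (1992), 623--679.

\bibitem[Rez91]{Rez91}
F.~Rezakhanlou.
Hydrodynamic limit for attractive particle systems on $\Z^d$.
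\emph{Comm. Math. Phys.} 140 (1991), 417--448.

\end{thebibliography}

\end{document}
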